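\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{The Adams-Novikov filtration and the commutativity of Moore spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Moore spectrum, $\E_n$-algebra, Adams-Novikov spectral sequence, motivic stable homotopy theory, Dyer-Lashof operation}

\begin{abstract}
Burklund proved that the Moore spectrum $S/p^q$ is an $\E_{q-1}$-algebra at odd primes, and he suspected that this is sharp. We show that it is not sharp at any odd prime. At every prime, including $2$, we construct $\E_n$-structures for $n$ as large as $(2-2/p-o(1))q$. When $p>2q$, we find the best possible $n$ to within one, and we find it exactly if $q$ is prime to $p-1$.
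\end{abstract}

\maketitle

\section{Introduction}

The Moore spectra $S/p^q$ are the simplest quotients of the sphere spectrum, and they are the standard test case for the construction of quotient rings in stable homotopy theory. Their multiplicative properties are far worse than those of the rings $\Z/p^q$. The spectrum $S/2$ has no unital multiplication. Work of Kraines and Kochman implies that $S/p$ is never an $\E_1$-algebra \cite[Example 3.3]{Ang08}. For larger $q$, finite amounts of associativity were constructed by Bhattacharya and Kitchloo \cite{Bha22} \cite{BK22}.

Let $n_p(q)$ be the largest $n$ for which $S/p^q$ admits an $\E_n$-algebra structure. Burklund \cite[Theorem 1.2]{Bur22} proved that $n_p(q)$ is unbounded. More precisely,
\[
n_p(q)\geq q-1 \quad (p \text{ odd}), \qquad n_2(q)\geq \lfloor 2q/3\rfloor-1.
\]
These are the best lower bounds that we know of in the literature. In the introduction to \cite{Bur22}, Burklund raises the question of whether they are sharp. He suspects that the first one is. He also suspects that at the prime $2$, an $\E_n$-structure exists as soon as $q\geq n+O(1)$.

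In this manuscript we disprove the first expectation. We confirm the second one with $o(n)$ in place of $O(1)$.

\subsection{Two sources of vanishing}

Our method has a parallel in the computation of the motivic modular forms spectrum by Isaksen, Kong, Li, Ruan, and Zhu \cite{IKLRZ23}. They work with two algebraic approximations to a single ring spectrum, namely the Adams and Adams-Novikov $E_2$-pages. Each approximation misses facts that are evident in the other. They combine the two in the $\C$-motivic category, where Adams-Novikov differentials appear as $\tau$-power torsion.

A similar pattern appears in our obstruction groups. The obstructions to an $\E_n$-structure on $S/p^q$ are generated by power operations on $p$. We have two ways of showing that they vanish.
\begin{enumerate}
\item Regard $p$ as the image of the generator $t$ of a free $\E_\infty$-ring. The mod $p$ homology of this ring shows that almost all operations on $t$ have large degree. The Adams-Novikov filtration cannot show this, because $p$ lies in internal degree zero.
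\item The remaining operations are generated by one class in degree $2p-3$. They generate a non-nilpotent algebra in homology. However, this class lifts to the motivic sphere, where everything above a line of small slope is annihilated by a fixed power of $\tau$. The relation $\tau\eta^4=0$ is the first example.
\end{enumerate}
The first computation already improves on Burklund's bound at odd primes. At the prime $2$, we need both.

\subsection{Techniques}

We use Burklund's obstruction theory as a black box, together with his strategy of applying it in a category in which the obstruction groups are zero. The new ingredient is the choice of category. We use modules over a graded $\E_\infty$-ring $G$ that contains a lift $t$ of $p$, and for which $G/t$ has a steep vanishing line.

The connectivity of $G/t$ is a homological stability statement. For the free ring, it goes back to Nakaoka \cite{Nak60}. The treatment of homological stability in terms of vanishing lines for graded algebras is due to Galatius, Kupers, and Randal-Williams \cite{GKRW}; see also \cite{RW25}.

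\subsection{Removing $\tau$-power torsion}

The main difficulty is that the groups in (2) are annihilated by some $\tau^\rho$, but they are not zero. Each multiplication by $\tau^\rho$ lowers the Adams-Novikov filtration, and there are infinitely many obstructions.

We remove the torsion before starting the obstruction theory. One multiplication by $\tau^\rho$ suffices for all weights between $w$ and $2w$, because the product of two elements in that range lies outside of it. This step costs $\rho/w$ in slope. The sum of these costs over $w=w_0,2w_0,4w_0,\ldots$ is as small as we like. See Proposition \ref{prop:B}.

\subsection{Main results}

\begin{thm}\label{thm:explicit}
Let $p$ be odd. Then $S/p^q$ admits an $\E_n$-algebra structure whenever
\[
1\leq n\leq \left(2-\frac2p-\frac2{p^2}\right)q-1.
\]
\end{thm}

In particular, $S/p^q$ is an $\E_q$-algebra if $p\geq5$ and $q\geq2$, or if $p=3$ and $q\geq9$. Thus Burklund's bound is not sharp at any odd prime. For example, $S/p^2$ is an $\E_2$-algebra for all $p\geq5$.

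\begin{thm}\label{thm:asymptotic}
Let $p$ be any prime, and let $\gamma<2-2/p$. There is a constant $c$ such that $n_p(q)\geq\gamma q-c$ for all $q$.
\end{thm}

At the prime $2$, this says that $S/2^q$ is an $\E_n$-algebra once $q\geq n+o(n)$. The previous threshold was $\frac32(n+1)$.

\begin{thm}\label{thm:exact}
We have $n_p(q)\leq 2q-1$ for all $p$ and $q$. If $p>2q$, then $n_p(q)$ is either $2q-2$ or $2q-1$. If in addition $q$ is prime to $p-1$, then $n_p(q)=2q-2$.
\end{thm}

The general upper bound is a finite version of a familiar $K$-theory argument (compare \cite{MNN15}), and we claim no novelty for it. The three theorems are proved in Sections \ref{sec:free}, \ref{sec:torsion}, and \ref{sec:upper} respectively.

\subsection{Future directions}

We do not determine $n_p(q)$ in general, and our results say nothing about whether $S/4$ is an $\E_1$-algebra.

\begin{problem}
Determine the growth rate of $n_p(q)$ for a fixed prime.
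\end{problem}

The limit points of $n_p(q)/q$ lie between $2-2/p$ and $2$. Burklund's expectation of a bounded error term at the prime $2$ remains open.

\begin{problem}
Decide whether $S/p^2$ is an $\E_3$-algebra for $p\geq5$.
\end{problem}

This is the first case that Theorem \ref{thm:exact} leaves undecided. See Remark \ref{rem:gcd}.

\subsection{Outline}

Section \ref{sec:background} collects the results that we quote. Section \ref{sec:free} contains the homology computation, and Section \ref{sec:torsion} combines it with the Adams-Novikov filtration. Section \ref{sec:upper} gives the upper bounds and is independent of the previous two sections, apart from its last paragraph. Section \ref{sec:tables} contains two tables.

\subsection{Conventions}

All spectra are localized at $p$, including $S$, $MU$, and complex $K$-theory. Homology has coefficients in $\F_p$ unless other coefficients are shown. We write $\Sym$ for the free $\E_\infty$-algebra functor, and we set
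\[
\sigma=2-2/p.
\]

\section{Background}\label{sec:background}

\subsection{Graded spectra}

A graded spectrum is a sequence $M=(M_w)_{w\geq0}$ of spectra. We call $w$ the weight, and we use the tensor product that adds weights. The symbol $M(w)$ denotes $M$ with its weights raised by $w$.

\begin{defn}
A graded spectrum $M$ has a \textbf{vanishing line} of slope $\gamma$ and intercept $c$ if $\pi_dM_w=0$ whenever $d<\gamma w-c$.
\end{defn}

Let $\Gamma_0$ be the constant graded $\E_\infty$-ring, with $S$ in each weight. A map $G\to\Gamma_0$ of graded $\E_\infty$-rings is the same as an $\E_\infty$-map $\bigoplus_wG_w\to S$.

\subsection{Obstruction theory}

\begin{thm}[{\cite[Proposition 2.4 and Corollary 2.7]{Bur22}}]\label{thm:Burklund}
Let $r:X\to\one$ be a map in a stable, presentably symmetric monoidal $\infty$-category, and let $n\geq1$. Suppose that $[\Sigma^dX^{\otimes k},\one/r]=0$ whenever $k\geq2$ and $2k-3\leq d\leq(n+1)(k-1)-1$. Then $\one/r$ admits an $\E_n$-algebra structure.
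\end{thm}

\begin{cor}\label{cor:criterion}
Let $G\to\Gamma_0$ be a map of graded $\E_\infty$-rings, and let $t$ be an element of $\pi_0G_1$ that maps to $p$. Suppose that $G/t$ has a vanishing line of slope $\gamma>0$ and intercept $c\geq1$. Then $S/p^q$ admits an $\E_n$-algebra structure whenever $1\leq n\leq\gamma q-c$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:Burklund} to the map $t^q:G(q)\to G$ of graded $G$-modules. The relevant groups are $\pi_d(G/t^q)_{qk}$. The spectrum $(G/t^q)_{qk}$ has a finite filtration with quotients $(G/t)_w$ for $q(k-1)+1\leq w\leq qk$. Its homotopy therefore vanishes in degrees less than $\gamma q(k-1)+\gamma-c$.

Our hypothesis gives $\gamma q\geq(n+1)+(c-1)$. For $k\geq2$, it follows that
\[
\gamma q(k-1)+\gamma-c\;\geq\;(n+1)(k-1)+(c-1)+\gamma-c\;>\;(n+1)(k-1)-1.
\]
Thus $G/t^q$ is an $\E_n$-algebra in graded $G$-modules. Forget the grading, and change base along $\bigoplus_wG_w\to S$. This functor is symmetric monoidal and exact, and it takes $G/t^q$ to $S/p^q$.
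\end{proof}

\subsection{Dyer-Lashof operations}\label{sec:DL}

We use lower indices. If $y$ has degree $|y|$ and weight $w$, then $\beta^\epsilon Q_iy$ has degree $p|y|+i(p-1)-\epsilon$ and weight $pw$. At odd primes, $\epsilon$ is $0$ or $1$, and $i$ must have the same parity as $|y|$. At the prime $2$, we always take $\epsilon=0$, and there is no parity condition.

Let $x$ be the fundamental class of a sphere. By \cite[Chapter I]{CLM76}, the homology of the free $\E_\infty$-ring on this sphere is a free graded commutative algebra (a polynomial algebra if $p=2$). Its generators are $x$ and the classes
\begin{equation}\label{eq:admissible}
\beta^{\epsilon_r}Q_{i_r}\cdots\beta^{\epsilon_1}Q_{i_1}x,
\qquad r\geq1,\quad i_r\geq1,\quad i_{l+1}\leq i_l-\epsilon_l .
\end{equation}

\subsection{The Adams-Novikov filtration}\label{sec:Gamma}

For a spectrum $Y$ and an integer $x$, define
\[
\Gamma^x(Y)=\Tot\,\tau_{\geq x}\bigl(Y\otimes MU^{\otimes\bullet+1}\bigr).
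\]
We write $\Gamma$ for $\Gamma(S)$. It is a filtered $\E_\infty$-ring, and $\Gamma(Y)$ is a $\Gamma$-module. Up to indexing and completion, $\Gamma$ is the filtered model for the $\C$-motivic sphere in \cite{GIKR21}. We write $\tau$ for the structure map $\Gamma^x\to\Gamma^{x-1}$, so the motivic element of that name corresponds to two of our steps.

We need the following standard properties.
\begin{enumerate}
\item The limit of $\Gamma^x(Y)$ as $x\to\infty$ is zero.
\item If $\pi_dY=0$ for $d<x$, then $\Gamma^x(Y)\simeq Y$.
\item The group $\pi_{x-s}\bigl(\Gamma^x(Y)/\Gamma^{x+1}(Y)\bigr)$ is the Adams-Novikov $E_2$-term $\Ext^{s,x}(Y)$.
\item The functor $\Gamma(-)$ preserves cofiber sequences that are short exact in $MU$-homology.
\end{enumerate}
Inverting $\tau$, i.e., taking the colimit as $x\to-\infty$, is a symmetric monoidal functor from $\Gamma$-modules to spectra.

For a real number $x$ and a $\Gamma$-module $U$, let $U^x$ mean $U^{\lceil x\rceil}$. For each real $\phi\geq0$, there is a graded $\E_\infty$-ring $\Gamma_\phi$ with
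\[
(\Gamma_\phi)_w=\Gamma^{\phi w}.
\]
There are compatible ring maps $\Gamma_\phi\to\Gamma_{\phi'}$ for $\phi\geq\phi'$. For $\phi=0$, we recover the constant ring $\Gamma_0$.

We also use two results of Devinatz, Hopkins, and Smith.

\begin{thm}[{\cite[Theorem 1 and Section 4]{DHS88}}]\label{thm:DHS}\mbox{}
\begin{enumerate}
\item If $f$ is a map of finite spectra and $MU\otimes f$ is null, then some tensor power of $f$ is null.
\item For each $\epsilon>0$, there is a constant $b$ and a non-zero finite spectrum $Y$ with torsion-free integral homology such that $\Ext^{s,x}(Y)=0$ for $s>\epsilon(x-s)+b$.
\end{enumerate}
\end{thm}

\section{The free ring}\label{sec:free}

Let $A=\Sym(S^0(1))$, and let $t$ be its generator. Thus $A_w$ is $\Sigma^\infty_+B\Sigma_w$. Define $A\to\Gamma_0$ by sending $t$ to $p$.

The first non-zero reduced homology group of $B\Sigma_p$ is in degree $2p-3$. It is generated by $\beta Q_2t$ if $p$ is odd, and by $Q_1t$ if $p=2$. By the Hurewicz theorem, this generator is the image of an element $\alpha$ of $\pi_{2p-3}A_p$. Let
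\[
E=\Sym\bigl(S^{2p-3}(p)\bigr),
\]
and define $E\to A$ by sending the generator to $\alpha$. We also write $\alpha$ for the generator of $E$, and for the Hurewicz images of both elements.

\begin{defn}
The \textbf{height} of a homology class $y$ of weight $w$ is the number $\delta(y)=|y|-\sigma w$.
\end{defn}

This is the height above the line of slope $\sigma$, and it has nothing to do with chromatic height. It is additive on products, and
\begin{equation}\label{eq:height}
\delta(\beta^\epsilon Q_iy)=p\,\delta(y)+i(p-1)-\epsilon.
\end{equation}

\subsection{Generators of negative height}

\begin{lem}\label{lem:negative}
The algebra generators of $H_*E$ that have negative height are the classes
\[
y_j=Q_1^j\alpha\quad(j\geq0),\qquad z_j=\beta y_j\quad(j\geq1,\ p\text{ odd}).
\]
The algebra generators of $H_*A$ that have negative height are $t$ and the images of these classes.
\end{lem}

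\begin{proof}
We build the generators \eqref{eq:admissible} one operation at a time, using \eqref{eq:height}. If $\delta(y)\geq0$ and $i\geq1$, then $\delta(\beta^\epsilon Q_iy)\geq0$. So we only need to consider operations on classes of negative height.

The height of $\beta^\epsilon Q_it$ is $(i-2)(p-1)-\epsilon$. At odd primes $i$ is even, so this is negative only for $\beta Q_2t$. At the prime $2$, it is negative only for $Q_1t$. In both cases we obtain $\alpha$, whose height is $-1$.

Now suppose that $y$ has height $-1$ and odd degree. The height of $\beta^\epsilon Q_iy$ is $(i-1)(p-1)-1-\epsilon$. At odd primes $i$ is odd, so at every prime this is negative only when $i=1$. The class $Q_1y$ again has height $-1$ and odd degree. The class $\beta Q_1y$ has height $-2$, and \eqref{eq:admissible} allows no further operations on it.

Finally, the classes $y_j$ and $z_j$ do satisfy the conditions in \eqref{eq:admissible}, both as operations on $\alpha$ and as operations on $t$.
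\end{proof}

Table \ref{tab:generators} lists these classes. Note that $t$ is a polynomial generator of $H_*A$, so $H_*(A/t)$ is the free algebra on the remaining generators.

\subsection{The explicit bound}

\begin{prop}\label{prop:A-line}
Let $p$ be odd. Then $A/t$ has a vanishing line of slope $\sigma-2/p^2$ and intercept $1$.
\end{prop}

\begin{proof}
Consider a non-zero monomial of weight $w$ in $H_*(A/t)$. The generator $y_0$ has odd degree, so it occurs at most once, and it contributes $-1$ to the height. Every other generator of negative height has weight at least $p^2$ and height at least $-2$. Therefore the monomial has height at least $-1-2w/p^2$. In other words, its degree is at least $(\sigma-2/p^2)w-1$.

Each $(A/t)_w$ is connective and of finite type, so the same bound holds in homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Apply Corollary \ref{cor:criterion} to $A$, using Proposition \ref{prop:A-line}.
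\end{proof}

\begin{rem}
This proof uses no special property of the element $p$. Let $p$ be odd, let $R$ be any $p$-local $\E_\infty$-ring, and let $v$ belong to $\pi_{2m}R$. Then $R/v^q$ is an $\E_n$-$R$-algebra in the range of Theorem \ref{thm:explicit}. To see this, replace $A$ by $\Sym(S^{2m}(1))$. The source and the target of each obstruction in weight $qk$ are both suspended $2mqk$ times.
\end{rem}

\begin{rem}
At the prime $2$, the powers of $\alpha$ limit the vanishing line of $A/t$ to slope $1/2$. This is worse than Burklund's slope $2/3$.
\end{rem}

\subsection{The quotient by $\alpha$}

The next result says that $\alpha$ accounts for everything below the line of slope $\sigma$. The ring $E$ acts on $S$ through its projection to weight zero.

\begin{prop}\label{prop:quotient}
At every prime, the graded spectrum $Q=(A/t)\otimes_ES$ has a vanishing line of slope $\sigma$ and intercept $0$.
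\end{prop}

\begin{proof}
Let $L$ be the subalgebra of $H_*E$ generated by the classes $y_j$ and $z_j$. By Lemma \ref{lem:negative}, both $H_*E$ and $H_*(A/t)$ are free $L$-modules. Moreover, the quotients
\[
N_E=H_*E\otimes_L\F_p,\qquad N_A=H_*(A/t)\otimes_L\F_p
\]
are concentrated in non-negative height. A change of rings gives
\[
\Tor^{H_*E}\bigl(H_*(A/t),\F_p\bigr)\cong\Tor^{N_E}(N_A,\F_p).
\]
The right side is also concentrated in non-negative height, since the homological degree only increases the total degree. The left side is the $E^2$-page of the K\"unneth spectral sequence for $H_*Q$. Each $Q_w$ is connective and of finite type, so the bound on homology implies the bound on homotopy.
\end{proof}

\section{$\tau$-power torsion}\label{sec:torsion}

\subsection{A factorization of $\tau^\rho$}

The following lemma is a version for modules of the theorem of Hopkins, Palmieri, and Smith on vanishing lines \cite{HPS99}. We need the module structure, so we give a proof.

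\begin{lem}\label{lem:U}
Let $0<\lambda<1$. There are integers $\rho$ and $c$, a $\Gamma$-module $U$, and maps of $\Gamma$-modules
\[
\Gamma^x\longrightarrow U^x\longrightarrow\Gamma^{x-\rho}
\]
such that the composition is $\tau^\rho$, and $\pi_dU^x=0$ for $d<\lambda x-c$.
\end{lem}

\begin{proof}
Call a $\Gamma$-module $M$ \emph{steep} if there is a constant $c$ such that $\pi_dM^x=0$ for $d<\lambda x-c$. Steep modules are closed under suspensions, shifts in filtration, and cofibers.

Choose $Y$ as in Theorem \ref{thm:DHS}(2), with $1+\epsilon=1/\lambda$. The homotopy of $\Gamma^x(Y)/\Gamma^{x+1}(Y)$ is concentrated in degrees at least $\lambda(x-b)$. Since the filtration is complete, $\Gamma(Y)$ is steep.

The integral homology of $Y$ is torsion-free. Therefore $Y$ has a cell structure whose skeleta give short exact sequences in $MU$-homology. It follows that $\Gamma(Y)$ is a finite cell $\Gamma$-module. Let $D\Gamma(Y)$ be its dual, and form the fiber sequence
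\[
I\xrightarrow{\ f\ }\Gamma\longrightarrow\Gamma(Y)\otimes D\Gamma(Y).
\]
After inverting $\tau$, the second map is the unit $S\to Y\otimes DY$. This map is split injective after tensoring with $MU$, because $MU\otimes Y$ is a non-zero free $MU$-module. By Theorem \ref{thm:DHS}(1), some power $f^{\otimes N}$ is null after inverting $\tau$. The module $I^{\otimes N}$ is compact, so $\tau^\rho f^{\otimes N}$ is null for some $\rho\geq0$.

Let $U$ be the cofiber of $f^{\otimes N}$. Then $\tau^\rho$ factors through $U$. The module $U$ has a finite filtration with quotients $\Gamma(Y)\otimes D\Gamma(Y)\otimes I^{\otimes i}$ for $0\leq i<N$. Each quotient is the tensor product of $\Gamma(Y)$ with a finite cell module, so $U$ is steep.
\end{proof}

\subsection{A ring with a vanishing line}

\begin{lem}\label{lem:lift}
The composition $E\to A\to\Gamma_0$ lifts to a map $E\to\Gamma_\sigma$ of graded $\E_\infty$-rings.
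\end{lem}

\begin{proof}
The ring $E$ is free on $\alpha$, and $\sigma p=2p-2$. So we need only lift one element of $\pi_{2p-3}\Gamma^0$ to $\pi_{2p-3}\Gamma^{2p-2}$. In internal degrees less than $2p-2$, the Adams-Novikov $E_2$-page of the sphere consists of $\Ext^{0,0}$ alone. Therefore $\pi_{2p-3}(\Gamma^0/\Gamma^{2p-2})$ is zero.
\end{proof}

\begin{prop}\label{prop:B}
Let $0<\gamma<\sigma$. The composition $E\to A\to\Gamma_0$ factors through a graded $\E_\infty$-ring $B$ that has a vanishing line of slope $\gamma$.
\end{prop}

\begin{proof}
Choose $\phi$ such that $\gamma<\phi<\sigma$. Apply Lemma \ref{lem:U} with $\lambda=\gamma/\phi$ to obtain $\rho$, $c$, and $U$. Choose a positive integer $w_0$ such that $2\rho/w_0\leq\sigma-\phi$, and set
\[
w_i=2^iw_0,\qquad\phi_0=\sigma,\qquad\phi_{i+1}=\phi_i-\rho/w_i.
\]
Then $\phi_i\geq\phi$ for all $i$.

We will construct graded $\E_\infty$-rings $E=B^0\to B^1\to\cdots$, together with compatible ring maps $B^i\to\Gamma_{\phi_i}$, such that:
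\begin{enumerate}
\item $B^i\to B^{i+1}$ is an equivalence in weights less than $w_i$.
\item $(B^{i+1})_w\simeq U^{\phi_iw}$ for $w_i\leq w<w_{i+1}$.
\end{enumerate}
Lemma \ref{lem:lift} starts the induction.

Suppose that $B^i\to\Gamma_{\phi_i}$ has been constructed. Let $J$ be the $B^i$-submodule of $B^i$ consisting of the weights $w\geq w_i$. Let $J'$ be the graded spectrum that is $U^{\phi_iw}$ in weights $w\geq w_i$ and is zero in lower weights. It is a module over $\Gamma_{\phi_i}$, and hence over $B^i$.

For $w\geq w_i$, we have $\phi_iw-\rho\geq\phi_{i+1}w$. So there are maps
\[
(B^i)_w\longrightarrow\Gamma^{\phi_iw}\longrightarrow U^{\phi_iw}\longrightarrow\Gamma^{\phi_iw-\rho}\longrightarrow\Gamma^{\phi_{i+1}w}.
\]
The middle two arrows come from maps of $\Gamma$-modules. The last arrow comes from an inequality between indices, and such arrows are coherently compatible with products because the indices form a partially ordered set. We therefore obtain maps of $B^i$-modules
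\[
J\longrightarrow J'\longrightarrow\Gamma_{\phi_{i+1}}.
\]
By Lemma \ref{lem:U}, their composition is the restriction to $J$ of the ring map $B^i\to\Gamma_{\phi_i}\to\Gamma_{\phi_{i+1}}$.

Let $M$ be the pushout of $B^i\leftarrow J\to J'$ in $B^i$-modules. It agrees with $B^i$ in weights less than $w_i$, and it agrees with $J'$ in all other weights. The previous paragraph provides a map $M\to\Gamma_{\phi_{i+1}}$ under $B^i$.

Define $B^{i+1}$ to be the free $\E_\infty$-$B^i$-algebra on the pointed module $B^i\to M$. That is,
\[
B^{i+1}=\Sym_{B^i}(M)\otimes_{\Sym_{B^i}(B^i)}B^i.
\]
Its universal property gives a map $B^{i+1}\to\Gamma_{\phi_{i+1}}$ of $B^i$-algebras. The filtration of $B^{i+1}$ by word length begins with $B^i\to M$, and its $k$th quotient is $\Sym^k_{B^i}(J'/J)$. For $k\geq2$, this quotient is concentrated in weights at least $2w_i=w_{i+1}$. Thus $M\to B^{i+1}$ is an equivalence in weights less than $w_{i+1}$. This proves (1) and (2).

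Let $B$ be the colimit of the rings $B^i$. It maps to $\Gamma_0$ under $E$. If $w_i\leq w<w_{i+1}$, then $B_w\simeq U^{\phi_iw}$. The homotopy of this spectrum vanishes in degrees less than $\lambda\phi w-c=\gamma w-c$. If $w<w_0$, then $B_w\simeq E_w$ is connective. Therefore $B$ has a vanishing line of slope $\gamma$ and intercept $\max(c,\gamma w_0)$.
\end{proof}

\subsection{The asymptotic bound}

\begin{proof}[Proof of Theorem \ref{thm:asymptotic}]
We may assume that $\gamma$ is positive. Choose $B$ as in Proposition \ref{prop:B}, with intercept $c\geq1$. Let
\[
G=A\otimes_EB.
\]
The maps from $A$ and $B$ to $\Gamma_0$ agree on $E$. So they induce a map $G\to\Gamma_0$ that takes $t$ to $p$.

We have $G/t=(A/t)\otimes_EB$. Filter the $E$-module $B$ by weight. Each filtration quotient is concentrated in a single weight, so $E$ acts on it through $S$. Consequently, $(G/t)_w$ has a finite filtration with quotients
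\[
Q_{w-v}\otimes B_v,\qquad0\leq v\leq w,
\]
where $Q$ is as in Proposition \ref{prop:quotient}. The homotopy of such a quotient vanishes in degrees less than
\[
\sigma(w-v)+\gamma v-c,
\]
and this number is at least $\gamma w-c$. Thus $G/t$ has a vanishing line of slope $\gamma$ and intercept $c$. Corollary \ref{cor:criterion} gives $n_p(q)\geq\gamma q-c-1$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Fix $q$, and let $u=1+p^q$. This is a unit in $\pi_0S$.

\subsection{A power operation in $K$-theory}

Let $C$ be the space of unordered configurations of $p$ points in $\mathbb{R}^{2q+1}$. We replace it by an equivalent finite complex of dimension $m=2q(p-1)$.

The unit $u$ gives a map $S^{2q+1}\to B^{2q+1}GL_1S$. After looping, we obtain a composition
\[
C\longrightarrow\Omega^{2q+1}S^{2q+1}\longrightarrow GL_1S.
\]
The corresponding element of the cohomotopy ring $\pi^0(C)$ is the $p$th total power $P(u)$.

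\begin{lem}\label{lem:K}\mbox{}
\begin{enumerate}
\item The group $\widetilde K^0(C)$ is cyclic of order $p^q$, and the image of $P(u)-u^p$ in this group is non-zero.
\item Let $p$ be odd and $q\geq2$, and let $C''$ be the $(2p-1)$-skeleton of $C$. Then $\widetilde K^0(C'')$ has order $p$, and $\widetilde K^0(C)\to\widetilde K^0(C'')$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\widetilde H^d(C;\Z_{(p)})$ is $\Z/p$ for $d=2(p-1)i$ with $1\leq i\leq q$, and it is zero otherwise. The restriction from $B\Sigma_p$ is surjective \cite[Chapter III]{CLM76}. The Atiyah-Hirzebruch spectral sequence then gives (2). It also shows that $\widetilde K^0(C)$ is a quotient of $\widetilde K^0(B\Sigma_p)$ of order $p^q$.

By \cite{Ati61}, the group $\widetilde K^0(B\Sigma_p)$ is a copy of $\Z_p$, and its elements are determined by their character values on a $p$-cycle. It is generated by $V-p$, where $V$ is the permutation representation. This generator has the value $-p$. The class $P(u)$ is represented by $(\C^u)^{\otimes p}$, which has the value $u$. Therefore
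\[
P(u)-u^p=\frac{u^p-u}{p}\,(V-p).
\]
The coefficient has $p$-adic valuation $q-1$, which proves (1).
\end{proof}

\subsection{Units of a Moore ring}

The following construction comes from the theory of orientations \cite[Section 3]{ACB19}.

\begin{lem}\label{lem:Z}
Suppose that $S/p^q$ is an $\E_n$-algebra, with $n\geq1$. There is a pointed space $Z$ and a map $g:Z\to B^{n+1}GL_1S$ with the following properties.
\begin{enumerate}
\item The class $u$ lifts to $\pi_{n+1}Z$.
\item $\pi_{n+1+i}Z\cong\pi_iS$ for $i>0$.
\item If a map $X\to GL_1S$ lifts along $\Omega^{n+1}g$, then its class in $\pi^0(X)$ has the form $1+p^qy$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the given algebra. The category of spectra over $R$ is $\E_n$-monoidal, and so is its forgetful functor to spectra \cite[Theorem 2.2.2.4]{Lur17}. Let $O$ be the component of the unit $S\to R$ in its space of objects. Then $O$ is a connected $\E_n$-space with an $\E_n$-map to $BGL_1S$. Let $g$ be the $n$-fold delooping of this map.

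The space $\Omega^{n+1}Z=\Omega O$ consists of the automorphisms of $S$ over $R$. It is the fiber of $\Omega^\infty S\to\Omega^\infty R$ over $1$. This fiber is a copy of $\Omega^\infty S$ that maps to $GL_1S$ by $y\mapsto1+p^qy$. All three properties follow.
\end{proof}

\begin{prop}\label{prop:2q}
The spectrum $S/p^q$ is not an $\E_{2q}$-algebra.
\end{prop}

\begin{proof}
Otherwise, Lemma \ref{lem:Z}(1) lifts the map $S^{2q+1}\to B^{2q+1}GL_1S$ to $Z$. After looping, Lemma \ref{lem:Z}(3) gives $P(u)=1+p^qy$ in $\pi^0(C)$. The reduced part of $p^qy$ vanishes in $K$-theory, which contradicts Lemma \ref{lem:K}(1).
\end{proof}

\subsection{One more dimension}

Let $p$ be odd. Recall that for $0<i<2p^2-2p-2$, the group $\pi_iS$ has order $p$ if $i\equiv-1\pmod{2p-2}$, and it is zero otherwise \cite[Chapter 1]{Rav86}.

\begin{prop}\label{prop:2q-1}
Suppose that $2\leq q<p$ and that $q$ is prime to $p-1$. Then $S/p^q$ is not an $\E_{2q-1}$-algebra.
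\end{prop}

\begin{proof}
Suppose that it is, and let $g:Z\to B^{2q}GL_1S$ be as in Lemma \ref{lem:Z}. Note that $m<2p^2-2p-2$, so all of the stable stems that appear below are in the range just described.

Let $J_k\subset\Omega S^{2q+1}$ be the $k$th stage of the James construction. It has cells in dimensions $2q,4q,\ldots,2qk$. The class $u$ gives a map $J_1\to Z$. The obstruction to extending a map from $J_{k-1}$ to $J_k$ lies in
\[
\pi_{2qk-1}Z\cong\pi_{2q(k-1)-1}S.
\]
For $2\leq k\leq p-1$, this group is zero because $p-1$ does not divide $q(k-1)$. So we obtain a map $J_{p-1}\to Z$.

There are now two maps from $J_{p-1}$ to $B^{2q}GL_1S$. One factors through $g$. The other is the restriction of the map $\Omega S^{2q+1}\to\Omega B^{2q+1}GL_1S$ determined by $u$. They agree on $J_1$. They are homotopic, because the obstructions lie in the even stems $\pi_{2q(k-1)}S=0$ for $2\leq k\leq p-1$. It follows that the composition
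\[
\Omega^{2q}J_{p-1}\longrightarrow\Omega^{2q+1}S^{2q+1}\longrightarrow GL_1S
\]
lifts along $\Omega^{2q}g$.

The inclusion $J_{p-1}\to\Omega S^{2q+1}$ is $(2qp-1)$-connected, so the first map in this composition is $(m-1)$-connected. Thus the $(m-1)$-skeleton $C'$ of $C$ lifts to $\Omega^{2q}J_{p-1}$. By Lemma \ref{lem:Z}(3), there is an element $y$ of $\pi^0(C')$ such that
\[
P(u)|_{C'}=1+p^qy.
\]

The obstruction to extending $y$ over $C$ lies in a sum of copies of $\pi_{m-1}S=\Z/p$. Hence $py$ extends to an element $\widetilde y$ of $\pi^0(C)$. The restriction $\pi^0(C)\to\pi^0(C')$ is injective because $\pi_mS=0$. Therefore
\[
P(u)=1+p^{q-1}\widetilde y.
\]

Since $q\geq2$, the complex $C'$ contains $C''$. So the reduced part of $\widetilde y$ is a multiple of $p$ in $\widetilde K^0(C'')$. By Lemma \ref{lem:K}(2), it is not a generator of the cyclic group $\widetilde K^0(C)$. Then the reduced part of $p^{q-1}\widetilde y$ vanishes in $\widetilde K^0(C)$, which contradicts Lemma \ref{lem:K}(1).
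\end{proof}

\begin{rem}\label{rem:gcd}
The hypothesis that $q$ is prime to $p-1$ is used only to extend over $J_{p-1}$. Without it, the obstructions lie in non-zero groups. We have not been able to control them.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Proposition \ref{prop:2q} gives $n_p(q)\leq2q-1$. For $q=1$ and $p$ odd, the equality $n_p(1)=0$ is the result of Kraines and Kochman quoted in the introduction.

Now let $q\geq2$ and $p>2q$. Then $2q(p+1)\leq p^2-1$, so
\[
\left(2-\frac2p-\frac2{p^2}\right)q-1=2q-1-\frac{2q(p+1)}{p^2}\geq2q-2.
\]
Theorem \ref{thm:explicit} gives $n_p(q)\geq2q-2$. If $q$ is prime to $p-1$, then Proposition \ref{prop:2q-1} gives the opposite inequality.
\end{proof}

\section{Tables}\label{sec:tables}

\begin{table}[ht]
\caption{Generators of negative height in $H_*A$}\label{tab:generators}
\begin{tabular}{lllll}
\toprule
generator & range & weight & degree & height\\
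\midrule
$t$ & & $1$ & $0$ & $-\sigma$\\
$y_j$ & $j\geq0$ & $p^{j+1}$ & $(2p-2)p^j-1$ & $-1$\\
$z_j$ & $j\geq1$, $p$ odd & $p^{j+1}$ & $(2p-2)p^j-2$ & $-2$\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{Some bounds on $n_p(q)$ at odd primes. The four middle columns are the lower bounds of Theorem \ref{thm:explicit}. The bold entry is exact by Theorem \ref{thm:exact}.}
\begin{tabular}{ccccccc}
\toprule
$q$ & \cite{Bur22} & $p=3$ & $p=5$ & $p=7$ & $p=11$ & upper bound\\
\midrule
$2$ & $1$ & $1$ & $2$ & $2$ & $2$ & $3$\\
$3$ & $2$ & $2$ & $3$ & $4$ & $\mathbf{4}$ & $5$\\
$4$ & $3$ & $3$ & $5$ & $5$ & $6$ & $7$\\
$5$ & $4$ & $4$ & $6$ & $7$ & $8$ & $9$\\
$9$ & $8$ & $9$ & $12$ & $14$ & $15$ & $17$\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
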